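\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\ListUnion}{\ensuremath{\mathsf{ListUnion}}}
\newcommand{\Solve}{\ensuremath{\mathsf{Solve}}}
\newcommand{\Flush}{\ensuremath{\mathsf{Flush}}}
\newcommand{\Tag}{\ensuremath{\mathsf{Tag}}}
\newcommand{\Test}{\ensuremath{\mathsf{Test}}}

\title{Structured Set Streaming in Optimal Space,\\ and Faster DNF Counting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Counting the solutions of a DNF formula and counting the distinct elements ($F_0$) of a stream both ask for the size of a union. Pavan, Vinodchandran, Bhattacharyya and Meel used this link to estimate $F_0$ over streams of DNF formulas, affine spaces and multidimensional ranges, in $O(n\eps^{-2}\log(1/\delta))$ bits for a universe of size $2^n$.

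We reduce the space for all three kinds of stream to $O(n+\eps^{-2}\log(1/\delta))$ bits, which is optimal even for streams of single elements. The amortized time per DNF term falls from $O(n^4\eps^{-2})$ to $\tO(n^2+\eps^{-1})$ for constant $\delta$. For ranges in $d$ dimensions the time has a factor $5^d$, so we give a second algorithm. Its time is nearly linear in $d$, and its space is $\eps^{-2}$ times a factor polylogarithmic in the other parameters, including $d$ and the stream length. Finally, we approximately count the solutions of a $k$-term DNF formula $\varphi$ in time $\tO(|\varphi|+k/\eps+1/\eps^2)$. This improves on the $O(|\varphi|/\eps^2)$ time of the Karp--Luby--Madras method.
\end{abstract}

\section{Introduction}

A \emph{structured set stream} is a sequence $S_1,S_2,\ldots$ of succinctly described subsets of $\{0,1\}^n$, and its $F_0$ is $|\bigcup_i S_i|$. If the items are singletons, estimating $F_0$ is the distinct elements problem. If they are conjunctions of literals, it is \#DNF. If they are products of intervals, it is the discrete form of Klee's measure problem. An item may have exponentially many elements, so an efficient algorithm cannot visit them one at a time. This paper asks how much memory and time that restriction costs.

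\subsection*{$F_0$ Estimation}

The space complexity for singletons is settled. Following Bar-Yossef et al.~\cite{BJKST} and Kane, Nelson and Woodruff~\cite{KNW}, B{\l}asiok~\cite{Bla} obtained $O(n+\eps^{-2}\log(1/\delta))$ bits, and Karayel~\cite{Kar} gave a simpler algorithm with the same bound. It is optimal whenever $\eps^{-2}\log(1/\delta)\le 2^{cn}$ for a small constant $c$~\cite{AMS,JW}.

The known bounds for structured sets are products of these two terms. For intervals, Pavan and Tirthapura~\cite{PT} use $O(n\eps^{-2}\log(1/\delta))$ bits. Pavan, Vinodchandran, Bhattacharyya and Meel~\cite{PVBM}, whose work is our starting point, achieve the same space for DNF formulas and affine spaces, with time $O(n^4\eps^{-2}\log(1/\delta))$ per term or affine space. For $d$-dimensional ranges with $n$-bit coordinates they give space $O(nd\,\eps^{-2}\log(1/\delta))$ and time $O((nd)^4n^d\eps^{-2}\log(1/\delta))$ per item.

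Later work used sampling to make the time polynomial in $d$. For a stream of at most $M$ ranges, Meel, Vinodchandran and Chakraborty~\cite{MVC} use $O(nd\,\eps^{-2}\log(M/\delta))$ bits. The dependence on $M$ was removed in~\cite{MCV}. The best bound of that kind is $\tO((nd)^2\eps^{-2})$ for constant $\delta$, due to Nandi et al.~\cite{Nandi}. Bhore et al.~\cite{BBCW} treat deletions and sliding windows. These sampling algorithms store $\Omega(\eps^{-2})$ points in full.

\subsection*{DNF Counting}

Karp, Luby and Madras~\cite{KLM} estimate the size of a union of $k$ sets with $O(k/\eps^2)$ size, sampling and membership queries. For a DNF formula of length $|\varphi|$ their method takes time $O(|\varphi|/\eps^2)$; see Burkhardt, Harris and Schmitt~\cite{BHS} for this form of the bound and for recent variants. Bringmann et al.~\cite{BLNRW} proved that $\Omega(k/\eps^2)$ such queries are necessary. They beat that bound for boxes in constant dimension, and note that the algorithm of~\cite{KLM} remains the state of the art for \#DNF.

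\subsection*{Our Contributions}

\begin{enumerate}
\item We estimate $F_0$ over DNF sets and affine spaces in the optimal $O(n+\eps^{-2}\log(1/\delta))$ bits, working memory included (Theorem~\ref{thm:dnf}). The expected amortized time per term is $\tO((n^2+\eps^{-1})\log(1/\delta))$. Thus the dependence on $1/\eps$ becomes linear, although one term may contain a constant fraction of the $\eps^{-2}$ sampled points.

\item For $d$-dimensional ranges we obtain the optimal $O(nd+\eps^{-2}\log(1/\delta))$ bits, and replace the factor $n^d$ in the time of~\cite{PVBM} by $5^d$ (Theorem~\ref{thm:range}).

\item For at most $M$ ranges in any dimension we obtain space $\eps^{-2}L^{O(1)}$ and time $nd\,\eps^{-2}L^{O(1)}$ per item, where $L=\log(Mnd/(\eps\delta))$ (Theorem~\ref{thm:high}). The dependence of the space on $n$ and $d$ is exponentially smaller than in~\cite{MVC}, and the space is optimal up to the factor $L^{O(1)}$.

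\item We give an FPRAS for \#DNF with running time $\tO((|\varphi|+k/\eps+1/\eps^2)\log(1/\delta))$ (Theorem~\ref{thm:count}). For example, with $\eps=1/k$ and terms of logarithmic width, the time falls from about $k^3$ to about $k^2$.
\end{enumerate}

We do not obtain optimal space together with polynomial time for ranges when the dimension is large and the stream is exponentially long.

\subsection*{Organization}

Section~\ref{sec:notation} fixes notation, and Section~\ref{sec:sub} gives two subroutines for affine spaces. Section~\ref{sec:opt} contains the optimal-space algorithms. Section~\ref{sec:high} treats ranges in high dimension, and Section~\ref{sec:count} treats \#DNF. Section~\ref{sec:end} lists what remains open.

\section{Notation}\label{sec:notation}

\subsubsection*{Streams}
Let $0<\eps,\delta\le1/2$ and $n\ge2$. We write $U_t$ for the union of the first $t$ items, $U$ for the final union, and $F=|U|$. An $(\eps,\delta)$-estimate lies in $(1\pm\eps)F$ with probability at least $1-\delta$. The stream is fixed in advance. The current item is read-only and may be reread until the next one arrives.

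Space counts all writable bits, including stored random seeds. Time is measured on a word RAM. The notation $\tO$ hides factors polylogarithmic in $n$, $d$ and $1/\eps$, and in Section~\ref{sec:count} also in $|\varphi|$. Logarithms are binary, and $C$ denotes a sufficiently large constant.

\subsubsection*{Hash functions}
A \emph{Toeplitz hash} is a map $x\mapsto Ax+c$ over $\F_2$, where $A$ is a random Toeplitz matrix and $c$ is a random vector. It is pairwise independent and has a seed of linear length. Over $\F_2$ or $\F_4$, an $N\times N$ Toeplitz matrix can be applied in time $\tO(N)$ by fast polynomial multiplication~\cite{Sch}. Cutting the polynomials into polylogarithmically many blocks keeps the space at $O(N)$ bits.

\subsubsection*{Expander walks}
We use the following standard estimate to repeat an algorithm with few random bits.

\begin{lemma}\label{lem:walk}
Let $0<\lambda\le 1/2$. From $O(s+l\log(1/\lambda))$ random bits one can generate $\sigma_1,\ldots,\sigma_l\in\{0,1\}^s$, each from the preceding one in time $O(s\log(1/\lambda))$, such that every function $\psi\ge0$ satisfies
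\[
\E\prod_i\psi(\sigma_i)\le(\E\psi+\lambda\max\psi)^l .
\]
In particular, for $\beta\le1/2$, a set of density at most $\beta$ contains half or more of the $\sigma_i$ with probability at most $(4(\beta+\lambda))^{l/2}$.
\end{lemma}

\begin{proof}
Take a random walk on a power of the Gabber--Galil expander~\cite{GG}, padding $s$ to be even. Its transition matrix is $W=uu^T+E$, where $u$ is the constant unit vector and $\|E\|\le\lambda$. Put $D=\mathrm{diag}(\psi)$ and $v=D^{1/2}u$, so that $\|v\|^2=\E\psi$. The expectation equals $v^T(D^{1/2}WD^{1/2})^{l-1}v$, and $\|D^{1/2}WD^{1/2}\|\le\|v\|^2+\lambda\max\psi$.

For the last claim, let $\psi$ be $1/(\beta+\lambda)$ on the set and $1$ elsewhere. The expectation is at most $2^l$, and Markov's inequality applies.
\end{proof}

\section{Two Subroutines for Affine Spaces}\label{sec:sub}

The first subroutine is the source of the factor $1/\eps$. It rests on a familiar fact from coding theory: either a subspace or its dual is small.

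\begin{proposition}\label{prop:list}
There is a zero-error algorithm \ListUnion\ that takes $m$ affine subspaces of $\{0,1\}^b$ and a cap $p\ge1$. It lists their union if the union has at most $p$ elements, and otherwise reports overflow. With $\beta=b+\log(2mp)$, it takes expected time $(m\sqrt p+p)\beta^{O(1)}$ and $O(p\beta)+\beta^{O(1)}$ bits of working memory.
\end{proposition}

\begin{proof}
First suppose that the subspaces lie in $\{0,1\}^\ell$, where $4p\le2^\ell<8p$. We compute the sum of their indicator functions at every point. A subspace $a+W$ of dimension at most $\ell/2$ is added point by point. For any other subspace,
\[
\mathbf 1_{a+W}(y)=\frac1{|W^\perp|}\sum_{\xi\in W^\perp}(-1)^{\xi\cdot a}(-1)^{\xi\cdot y}
\]
has at most $2^{\ell/2}$ nonzero Fourier coefficients, and we add these to a second array. One fast Walsh--Hadamard transform of that array completes the sum. After scaling by $2^\ell$, all numbers are integers of $O(\beta)$ bits. This finds the union within the stated bounds.

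In general, let $Z_i$ be the set of length-$i$ prefixes of the union. It is itself a union of $m$ affine subspaces. We compute $Z_0,Z_1,\ldots,Z_b$ in turn, and report overflow if one has more than $p$ elements.

The set $Z_i$ is contained in the at most $2p$ candidates $Z_{i-1}\times\{0,1\}$. Choose a random linear map $\pi:\{0,1\}^i\to\{0,1\}^\ell$ and compute $\pi(Z_i)$ as above. If a candidate $y$ shares its image with no other candidate, then $y\in Z_i$ exactly when $\pi(y)\in\pi(Z_i)$. Each candidate is decided in this way with probability at least $1/2$. Hence $O(\log 2p)$ independent maps decide all of them in expectation.
\end{proof}

Gaussian elimination uses quadratic memory, which we cannot afford. We use a variant of Wiedemann's method~\cite{Wie} instead.

\begin{proposition}\label{prop:solve}
Let $A$ be a matrix over $\F_2$ with at most $N$ rows and columns. Suppose that $A$ and $A^T$ can be applied to a vector in time $\tau\ge N$ and $O(N)$ bits. There is a zero-error algorithm \Solve\ that finds a solution of $Ax=c$ or reports that none exists, in expected time $\tO(N\tau)$ and $O(N)$ bits.
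\end{proposition}

\begin{proof}
Pad $A$ to a square matrix and work over $\F_4$. Let $W$ be its image, of dimension $r$, and suppose that $c\in W$. Choose a random Toeplitz matrix $Q$ and put $B=AQ$. For $v\ne0$ the vector $Bv$ is uniform in $W$. Since $W$ has $(4^r-1)/3$ one-dimensional subspaces, $B$ is a bijection on $W$ with probability at least $2/3$. In that case the least-degree monic polynomial $\mu$ with $\mu(B)c=0$ has $\mu(0)\ne0$. This gives a polynomial $\nu$ with $c=B\nu(B)c$, so $x=Q\nu(B)c$ is a solution. If $x=x_0+\omega x_1$ in the basis $1,\omega$ of $\F_4$, then $Ax_0=c$ over $\F_2$.

To find $\mu$, choose a random vector $u$ and apply the Berlekamp--Massey algorithm to $(u^TB^ic)_{i<2N}$. The result divides $\mu$. For each irreducible factor $\pi$ of $\mu$, it fails to divide $\mu/\pi$ whenever $u^T(\mu/\pi)(B)c\ne0$, which has probability $3/4$. So the least common multiple of $O(\log N)$ results equals $\mu$ with probability at least $1/2$. All these steps take time $\tO(N\tau)$ and keep $O(1)$ vectors and polynomials.

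If $Ax=c$ has no solution, then the system $A^Ty=0$, $c^Ty=1$ has one. We alternate attempts on the two systems until a solution of one is found and verified.
\end{proof}

We use \Solve\ in two ways. Let $V$ be the solution set of a system.
\begin{description}
\item[Images.] If $g$ is an affine map to $b$ bits, then $b+1$ calls describe $g(V)$. Find one point $y\in g(V)$. For each $i\le b$, look for a point of $g(V)$ that first differs from $y$ in position $i$. The differences from $y$ form a basis of $g(V)-y$.
\item[Enumeration.] The lexicographically next point of $V$ is found with $O(N)$ calls by prefix search, as in~\cite{PVBM}. Only the current point is stored.
\end{description}

\section{From Affine Spaces to Streaming: Optimal Space}\label{sec:opt}

The underlying singleton sketch is not new. Counting occupied bins is from~\cite{BJKST}, and two-stage hashing with levels stored relative to a cutoff is from~\cite{KNW}. Expander walks and compressed offsets are from~\cite{Bla}. Raising the cutoff when memory fills, and nesting two walks, are from~\cite{Kar}. Our task is to update such a sketch by a whole set, quickly and in little memory. For this we need an analysis that allows the cutoff to be raised for several reasons.

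\subsection{Sketch Properties}

Let $K$ be the least power of $4$ with $K\ge C^2/\eps^2$. Put $\kappa=K/C$ and $b=3\log K$. A \emph{seed} specifies three independent functions:
\begin{itemize}
\item Toeplitz hashes $h:\{0,1\}^n\to\{0,1\}^n$ and $g:\{0,1\}^n\to\{0,1\}^b$;
\item a $(b+2)$-wise independent polynomial hash $f:\{0,1\}^b\to[K]$.
\end{itemize}
A seed has $O(n+b^2)$ bits. The \emph{level} of $x$ is the number of leading zeros of $h(x)$. For a set $S$, let $S^{(r)}$ be its elements of level at least $r$. For $r\le n$, the size of $S^{(r)}$ has mean $|S|2^{-r}$ and variance at most its mean.

To cover ranges as well, we allow \emph{envelopes} $U_t^+\supseteq U_t$. These increase with $t$, do not depend on the seed, and satisfy $|U_t^+|\le\Gamma|U_t|$ for a fixed $\Gamma$. For DNF sets and affine spaces, $U_t^+=U_t$ and $\Gamma=1$.

Call level $r$ \emph{crowded} at time $t$ if one of the following holds:
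\[
\text{(a) }\sum_{j\ge r}|U_t^{(j)}|>K,\qquad
\text{(b) }U_t^{(r+b+1)}\ne\emptyset,\qquad
\text{(c) }|(U_t^+)^{(r)}|>\Gamma K .
\]
A crowded level stays crowded, and every level below it is crowded. By Markov's inequality,
\begin{equation}\label{eq:crowd}
\Pr[\text{level $r$ is crowded at time $t$}]\le 4|U_t|2^{-r}/K .
\end{equation}
A sketch has an integer \emph{cutoff} $q\ge0$. It is \emph{valid} at time $t$ if
\begin{enumerate}
\item every level $0\le r<q$ is crowded;
\item $U_t^{(q+b+1)}=\emptyset$;
\item the sketch determines the nested sets $T_r=f(g(U_t^{(r)}))$ for all $r\ge q$.
\end{enumerate}
Let $\phi(z)=K(1-(1-1/K)^z)$. The \emph{estimate} of a sketch is $2^r\phi^{-1}(|T_r|)$, where $r\ge q$ is least with $|T_r|\le2\kappa$.

\begin{lemma}\label{lem:acc}
For all but a $1/32$ fraction of seeds, every sketch that is valid at the end of the stream has its estimate in $(1\pm\eps/2)F$.
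\end{lemma}

\begin{proof}
We first show that a fixed set $Z$ of size $1\le z\le K/4$ satisfies
\begin{equation}\label{eq:bins}
\E\,(|f(Z)|-\phi(z))^2\le2z^2/K .
\end{equation}
For fully random $f$, the mean of $|f(Z)|$ is $\phi(z)$. Resampling one value changes $|f(Z)|$ by at most one, and does so with probability at most $2z/K$. The Efron--Stein inequality bounds the variance by $z^2/K$.

By the Bonferroni inequalities, $(b+2)$-wise independence determines the probability that one or two given bins are empty to within $(2z/K)^{b+2}\le1/(4K^3)$. The left side of~\eqref{eq:bins} expands into $K^2$ terms, one for each ordered pair of bins. Each differs from its fully random value by at most $3/(4K^3)$. This proves~\eqref{eq:bins}.

The case $F=0$ is immediate. Otherwise let $r^*\ge0$ be least with $F2^{-r^*}\le8\kappa$. By~\eqref{eq:crowd}, level $r^*$ is crowded with probability at most $32/C$. If it is not crowded, then $q\le r^*$.

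Let $\mathcal I=\{0\}$ if $F\le2\kappa$, and let $\mathcal I=\{r^*,\ldots,r^*+3\}$ otherwise. In the second case every $r\in\mathcal I$ has $\kappa/4<F2^{-r}\le8\kappa$, and in particular $r\le n$. With probability $1-O(1/C)$, the following hold for every $r\in\mathcal I$:
\begin{itemize}
\item $z_r=|U^{(r)}|$ lies in $(1\pm\eps/8)F2^{-r}$, by Chebyshev's inequality (and trivially if $r=0$);
\item $g$ is injective on $U^{(r)}$, since $z_r^2/2^b\le1/K$;
\item $\bigl||T_r|-\phi(z_r)\bigr|\le\eps z_r/8$, by~\eqref{eq:bins}.
\end{itemize}
Then the largest $r\in\mathcal I$ has $|T_r|\le z_r\le2\kappa$. If $r^*>0$, then $F2^{-r^*}>4\kappa$, and $\phi(z)\ge z(1-z/K)$ gives $|T_{r^*}|>2\kappa$. So the estimate uses a level in $\mathcal I$. The derivative of $\phi^{-1}$ is at most $4/3$ on $[0,K/4]$. Hence $\phi^{-1}(|T_r|)$ is within $\eps z_r/6$ of $z_r$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:amp}
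Suppose that a valid sketch can be maintained in $O(K)$ bits besides its seed and cutoff, using $O(n+K)$ bits of working memory. Then $O(\log(1/\delta))$ sketches, kept in $O(n+K\log(1/\delta))$ bits altogether, give an $(\eps,\delta)$-estimate.
\end{lemma}

\begin{proof}
We use Lemma~\ref{lem:walk} with $\lambda=1/(32n)$. A \emph{group} consists of $l$ sketches with seeds $\sigma_1,\ldots,\sigma_l$ from one walk, and it outputs their median estimate. Half or more of these seeds are exceptional in Lemma~\ref{lem:acc} with probability at most $2^{-l}$. If $\delta\ge1/n$, one group with $l=\lceil\log(1/\delta)\rceil$ suffices, and its cutoffs take $O(\log^2n)=O(n)$ bits.

For $\delta<1/n$ we must compress the cutoffs. For $0\le j\le n$, let \emph{epoch} $j$ consist of the times with $2^{j-1}<|U_t|\le2^j$. While the union is empty, all cutoffs are zero. For a nonempty epoch, let $\Lambda$ be the largest level in the union at its first time. Let $q^+$ be the least uncrowded level at its last time. Throughout the epoch, a valid sketch has $\Lambda-b\le q\le q^+\le n+1$.

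For $i\ge0$, inequality~\eqref{eq:crowd} gives $\Pr[q^+>j+i]\le2^{-i}$, and Chebyshev's inequality gives $\Pr[\Lambda<j-i]\le2^{1-i}$. Thus $|q-j|\le D_j$ throughout the epoch, where
\[
D_j=\min\{n+1,\ b+\max(q^+-j,0)+\max(j-\Lambda,0)\}
\]
depends only on the seed and has mean at most $b+6$.

By Lemma~\ref{lem:walk}, $\E\prod_i(2+D_j(\sigma_i))\le(b+9)^l$. Except with probability $2^{-l}$, therefore,
\[
\sum_i\log(2+D_j(\sigma_i))\le l\log(2b+18).
\]
Store the first cutoff in full, and store the differences of consecutive cutoffs in a self-delimiting code of logarithmic length. When the displayed inequality holds, this takes $O(\log n+l\log b)$ bits throughout epoch $j$. A group that exceeds this allowance is abandoned and outputs zero. With $l=\lceil\log(32n(n+2))\rceil$, the fraction of walks for which a group can be abandoned or inaccurate is at most $(n+2)2^{-l}\le1/(32n)$.

Generate the random bits of $l'=\lceil2\log(1/\delta)/\log n\rceil$ groups by a second walk, and output the median of their outputs. It fails with probability at most $(4n)^{-l'/2}\le\delta$. There are $ll'=O(\log(1/\delta))$ sketches, and the outer walk takes $O(n+b^2+\log(1/\delta))$ bits.

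For each item we regenerate the seeds in order and decompress the cutoffs of one group at a time. All sketches share the working memory. Estimates are computed in floating point to relative error $\eps/4$, with $O(\log n+\log K)$ bits each. The total space is as claimed.
\end{proof}

\subsection{DNF Sets and Affine Spaces}

\begin{theorem}\label{thm:dnf}
An $(\eps,\delta)$-estimate of $F_0$ over a stream of DNF formulas in $n$ variables can be computed in $O(n+\eps^{-2}\log(1/\delta))$ bits. If the formulas have $m$ terms in total, the expected total time is
\[
\tO\bigl((m(n^2+\eps^{-1})+\eps^{-2})\log(1/\delta)\bigr).
\]
The same holds for $m$ affine spaces, each given by at most $n$ equations, with $n^3$ in place of $n^2$. The algorithm need not know $m$.
\end{theorem}

\begin{proof}
Treat each term as a separate item, and skip empty items. Every item $V$ is then an affine space, and so is every $V^{(r)}$. A call to \Solve\ on the equations of $V$, together with some rows of $h$ and $g$, takes expected time $\tO(n^2)$ for a term and $\tO(n^3)$ for a general affine space.

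The sketch has a \emph{buffer} for recent items and a \emph{table} that holds the sets $T_r$ for all earlier items. Initially both are empty and $q=0$. An item $V$ is processed as follows.
\begin{enumerate}
\item Find the largest level $\Lambda$ in $V$ by binary search, and set $q\gets\max(q,\Lambda-b)$.
\item Append to the buffer a record of the affine spaces $g(V^{(r)})$ for $q\le r\le q+b$.
\item If the buffer holds $\sqrt K$ records, call \Flush.
\end{enumerate}
The routine \Flush, which is also called at the end of the stream, runs through $r=q+b,\ldots,q$. It lists the union $Y_r$ of the buffered spaces for level $r$, and adds $f(Y_r)$ to $T_r$. If it finds that $|Y_r|>K$ or $\sum_{j\ge r}|T_j|>K$, it stops, sets $q\gets r+1$ and discards the lower levels. Finally it empties the buffer.

\emph{Validity.} Step 1 raises $q$ only past levels crowded by (a)--(c), namely by (b), and it ensures the second condition of validity. Either stopping condition of \Flush\ implies (a) for level $r$. A record or table made with cutoff $q'$ describes levels $q',\ldots,q'+b$, and its items have no higher level. Since $q$ never decreases, the third condition holds.

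\emph{Space.} The table stores, for each bin, the number of stored sets $T_r$ containing it. These numbers determine the nested sets, and take at most $2K$ bits in unary. The buffer takes $O(\sqrt K\,b^3)=O(K)$ bits. No absolute level other than $q$ is stored. Instead, each record and the table carry the amount by which $q$ has risen since they were made, capped at $b+1$. During \Flush\ we keep the old table, the new table, and one $K$-bit vector for the current $T_r$.

It remains to list $Y_r$ in $O(K)$ bits. We search the binary prefixes depth first, starting from the empty prefix. At prefix $u$, call \ListUnion\ with cap $p=\lceil K/b\rceil$ on the parts of the buffered spaces that begin with $u$. On overflow, recurse on $u0$ and $u1$. Stop once more than $K$ strings have been listed. At each depth, every overflowing prefix except the last has been listed completely, so at most $K/p+1\le b+1$ prefixes overflow. There are thus $O(b^2)$ calls. Each takes $O(K)$ bits and expected time $\tO(\sqrt K\sqrt p+p)=\tO(K)$.

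\emph{Time.} Steps 1 and 2 make $O(\log n+b^2)$ calls to \Solve\ and update $O(\sqrt K)$ offsets. \Flush\ takes expected time $\tO(K)$, once per $\sqrt K$ items and once at the end. Lemma~\ref{lem:amp} completes the proof.
\end{proof}

\subsection{Multidimensional Ranges}

A range is a product $R=I_1\times\cdots\times I_d$ of intervals in $\{0,\ldots,2^n-1\}$. Its DNF representation may need $n^d$ terms~\cite{PVBM}. We instead enclose $R$ in a single affine space and discard the hashed points that fall outside $R$. Bhore et al.~\cite{BBCW} similarly enclose convex bodies of constant dimension in rotated boxes.

\begin{lemma}\label{lem:hull}
Each range $R$ has an affine space $A(R)\supseteq R$, given by at most $nd$ equations in at most two variables each, such that every family of ranges satisfies $|\bigcup_j A(R_j)|\le5^d|\bigcup_jR_j|$.
\end{lemma}

\begin{proof}
For an interval $I$, let $s\ge0$ be least such that $I$ meets at most two dyadic blocks of length $2^s$. Let $J(I)$ be the union of these blocks. It consists of the strings whose first $n-s$ bits equal one of two given prefixes. This set is affine: the bits on which the prefixes agree are fixed, and the other prefix bits are determined by any one of them. Put $A(R)=\prod_iJ(I_i)$.

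If $s=0$, then $J(I)=I$. Otherwise $J(I)$ consists of four consecutive blocks of length $2^{s-1}$, and $I$ meets at least three of them. In both cases $J(I)$ extends $I$ by at most $2|I|$ on each side. Applying this to the maximal intervals of a union gives $|\bigcup J(I)|\le5|\bigcup I|$ for every family of intervals.

Now replace $I_i$ by $J(I_i)$ in all the ranges, one coordinate $i$ at a time. On each line parallel to axis $i$, the union grows by a factor of at most $5$.
\end{proof}

\begin{theorem}\label{thm:range}
An $(\eps,\delta)$-estimate of $F_0$ over $d$-dimensional ranges can be computed in $O(nd+\eps^{-2}\log(1/\delta))$ bits, with expected time $\tO(5^d(nd)^3\eps^{-2}\log(1/\delta))$ per item. The stream may have any length.
\end{theorem}

\begin{proof}
Use the sketch on $N=nd$ bits, with $\Gamma=5^d$ and $U_t^+=\bigcup_{j\le t}A(R_j)$. We keep a table as before, and no buffer. For an item $R$, the points of $A(R)^{(r)}$ can be enumerated in $O(N)$ bits and expected time $\tO(N^3)$ each.

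First raise $q$ to the least $r\ge q$ with $|A(R)^{(r)}|\le5^dK$. We find it by binary search, stopping each enumeration after $5^dK+1$ points. The levels passed over are crowded by (c). For every $r\ge q$, we can now list $R^{(r)}$ by enumerating $A(R)^{(r)}$ and testing membership in $R$.

If $R^{(q)}$ is nonempty, find its largest level $\Lambda$ and set $q\gets\max(q,\Lambda-b)$. Then, for $r=q+b,\ldots,q$, add $f(g(R^{(r)}))$ to $T_r$, stopping with $q\gets r+1$ if $\sum_{j\ge r}|T_j|>K$. Validity and the space bound follow as in Theorem~\ref{thm:dnf}. There are $O(\log N+b)$ enumerations of $O(5^dK)$ points each. Now apply Lemma~\ref{lem:amp}.
\end{proof}

\section{Ranges in High Dimension}\label{sec:high}

Theorem~\ref{thm:range} takes polynomial time when $d=O(\log(n/\eps))$. For larger $d$ we start from the sampling method of~\cite{MVC}. When a range arrives, that method deletes the stored points lying in it and then samples it afresh. A stored point is used only to answer later membership tests, so we replace it by a short tag that answers those tests.

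The idea is that a later range with non-negligible overlap can draw a correlated point that differs from the stored one in few coordinates. A syndrome then corrects those coordinates. Correlating samples through shared rejection trials is a known technique~\cite{KT}, as is recovering a string from a nearby string and a syndrome~\cite{DORS}.

In this section we identify $\{a,\ldots,a'-1\}$ with the real interval $[a,a')$, so that size becomes volume. Let $M$ bound the stream length. Fix an integer $\ell\ge\log(Mnd)$, and put $\gamma=2^{-\ell}$ and $w=2\ell+2$.

\subsection{Sampling from an Interval}

A \emph{coordinate seed} $\omega$ consists of a uniform multiple $\theta$ of $2^{-w}$ in $(1/2,1]$, and $5\ell$ independent uniform residues modulo $2^w$. It has $O(\ell^2)$ bits. Given an interval $I$, let $s$ be the least integer with $|I|\le\theta2^s$. Then $0\le s\le n+1$ and $2^{s-2}<|I|\le2^s$. Hence
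\[
S=\{j\in\mathbb Z: j2^{s-w}\in I\}
\]
consists of between $2^{w-2}$ and $2^w$ consecutive integers.

A residue \emph{hits} $S$ if some $j\in S$ has that residue. Choose the $j$ given by the first hit, or $j=\min S$ if there is none. The \emph{label} of $I$ is $(s,j)$, and its \emph{sample} is $j2^{s-w}$.

\begin{lemma}\label{lem:int}
The distribution function of the sample is everywhere within $O(\gamma^2)$ of that of a uniform point of $I$. If $I$ and $I'$ intersect, their labels under the same seed differ with probability at most $3\Delta+O(\gamma^2)$, where
\[
\Delta=\Delta(I,I')=\ln\frac{|I|\,|I'|}{|I\cap I'|^2}.
\]
\end{lemma}

\begin{proof}
There is no hit with probability at most $(3/4)^{5\ell}\le\gamma^2$. Given $\theta$ and a hit, $j$ is uniform in $S$, and $|S|\ge\gamma^{-2}$. This proves the first claim.

For the second, assume $|I|\le|I'|$ and $\Delta<1/2$. Note that $\ln(|I'|/|I|)\le\Delta$. The scales differ only if $\theta2^s\in[|I|,|I'|)$ for some integer $s$. These $\theta$ form at most two intervals of total length at most $\Delta$, so this has probability at most $2\Delta+O(\gamma^2)$.

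Fix a $\theta$ for which the scales agree. Suppose that both sets are hit and that the chosen indices $j,j'$ both lie in $S\cap S'$. Then the first hit of each set also hits the other, so $j=j'$. Hence the indices differ with probability at most
\[
\Bigl(1-\frac{|I\cap I'|}{|I|}\Bigr)+\Bigl(1-\frac{|I\cap I'|}{|I'|}\Bigr)+O(\gamma^2)\le\Delta+O(\gamma^2).\qedhere
\]
\end{proof}

\subsection{Replacing Points by Tags}

We use Braverman's theorem~\cite{Bra}: for every fixed depth, any $(\log(\Sigma/\gamma))^{O(1)}$-wise independent distribution on bits fools unbounded fan-in Boolean circuits of size $\Sigma$ and that depth to within $\gamma$.

\begin{proposition}\label{prop:tag}
There are algorithms \Tag\ and \Test, each using time $nd\,\ell^{O(1)}$ and $\ell^{O(1)}$ bits, with the following properties. For a range $R$, $\Tag(R)$ returns a random tag of $\ell^{O(1)}$ bits, which together with $R$ determines a point $x\in R$.
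\begin{enumerate}
\item For every union $Q$ of at most $M$ ranges, $\Pr[x\in Q]=|R\cap Q|/|R|\pm O(\gamma)$.
\item For every range $R'$ with $|R'|\le2|R|/\gamma$, \Test\ decides whether $x\in R'$ from the tag and $R'$ alone, with error probability $O(\gamma)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $k$-wise independent coordinate seeds $\omega_1,\ldots,\omega_d$ by polynomial hashing, for a sufficiently large $k=\ell^{O(1)}$. Let $(s_i,j_i)$ and $x_i$ be the label and sample of $I_i$ under $\omega_i$.

\emph{Property 1.} For each $i$, sort all possible coordinate seeds by the sample they give in $I_i$. Let $v_i$ be the rank of $\omega_i$, counted from zero. Ranking is a bijection, so the bits of $v_1,\ldots,v_d$ are $k$-wise independent and uniform. An interval condition on $x_i$ is an interval condition on $v_i$, which is a CNF with $O(\ell^2)$ clauses. Thus the event $x\in Q$ is computed by a depth-three circuit of size $2^{O(\ell)}$. By Braverman's theorem, making the seeds fully independent changes its probability by at most $\gamma$.

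Now couple each $x_i$ monotonically with a uniform point of $I_i$. By Lemma~\ref{lem:int}, a given endpoint separates the two with probability $O(\gamma^2)$. There are at most $2Md\le2/\gamma$ endpoints, which proves Property 1.

\emph{The tag.} Let $D=\lceil C\ell\rceil\le k$. Take a field $\F$ of characteristic two and size $2^{O(\ell)}$, with $|\F|>d(n+w)/\gamma$, that is large enough to encode the symbols
\[
\sigma_i=(s_i,\ j_i\bmod2^{w+3\ell+1}).
\]
Fix distinct nonzero $\alpha_1,\ldots,\alpha_d\in\F$. Regard the $d(n+w)$ bits of $x$ as the coefficients of a polynomial $P_x$, and choose an independent uniform $\beta\in\F$. The tag consists of
\begin{itemize}
\item the hash function that generates the coordinate seeds;
\item the Reed--Solomon syndrome $(\sum_i\sigma_i\alpha_i^e)_{0\le e<2D}$;
\item the checksum $(\beta,P_x(\beta))$.
\end{itemize}

\emph{The test.} Compute the symbols of $R'=\prod_i I_i'$ under the same seeds, and subtract their syndrome from the stored one. Use Berlekamp--Massey decoding to find a correction in at most $D$ positions. For each corrected symbol $(s,\bar j)$, let $\hat x_i$ be the least point $j2^{s-w}\in I_i'$ such that $j$ has residue $\bar j$. Reject if any of these steps fails. Otherwise accept exactly when $P_{\hat x}(\beta)=P_x(\beta)$.

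\emph{Property 2.} The point $\hat x$ lies in $R'$ and does not depend on $\beta$. If $x\notin R'$, then $\hat x\ne x$, so the test accepts with probability at most $\gamma$.

It remains to bound false rejections. If $|R\cap R'|<\gamma|R|$, then $\Pr[x\in R']=O(\gamma)$ by Property 1. Otherwise
\[
\sum_i\Delta(I_i,I_i')=\ln\frac{|R|\,|R'|}{|R\cap R'|^2}\le\ln(2\gamma^{-3}).
\]
By Lemma~\ref{lem:int}, the expected number of differing labels is $\mu=O(\ell)$. By $D$-wise independence, $D$ or more differ with probability at most $\mu^D/D!\le\gamma$. Outside that event, decoding recovers every $\sigma_i$.

The same display gives $|I_i'|\le2\gamma^{-3}|I_i|\le2^{s_i+3\ell+1}$. So at most one point of $I_i'$ matches $\sigma_i$. If $x\in R'$, it follows that $\hat x=x$ and the test accepts.

\emph{Resources.} Both algorithms handle one coordinate at a time and accumulate the syndrome and checksum. Decoding takes time $d\,\ell^{O(1)}$ and stores only $O(D)$ field elements. Each long number is obtained from the current endpoints and $O(\ell)$-bit numbers by a constant number of additions, subtractions, shifts and roundings. Its bits can therefore be generated in order from the read-only item, with $O(\ell)$ bits of memory. This suffices for all comparisons, residues and checksums.
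\end{proof}

\subsection{The Streaming Algorithm}

\begin{theorem}\label{thm:high}
Given a bound $M$ on the stream length, let $L=\log(Mnd/(\eps\delta))$. An $(\eps,\delta)$-estimate of $F_0$ over $d$-dimensional ranges can be computed in $\eps^{-2}L^{O(1)}$ bits, with worst-case time $nd\,\eps^{-2}L^{O(1)}$ per item.
\end{theorem}

\begin{proof}
Put $B=\lceil C\eps^{-2}L\rceil$, and choose $\ell=O(L)$ with $\gamma\le\eps\delta/(CBM^2nd)$. For each range $R_t$, compute a floating-point number $v_t\in[(1-\gamma)|R_t|,|R_t|]$ with $O(\ell)$ bits.

The range $R_t$ has $B$ independent \emph{candidates}. Each consists of $v_t$, a tag from $\Tag(R_t)$, and an independent uniform mark $u\in\{\gamma,2\gamma,\ldots,1\}$. A candidate is \emph{selected at scale $W$} if $uW\le v_t$. The scale $W$ is a power of two, initially $1$. Whenever it rises, we discard the candidates that are no longer selected. On receiving $R_t$:
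\begin{enumerate}
\item If $W<v_t$, raise $W$ to the least power of two that is at least $v_t$.
\item Delete every stored candidate that \Test\ places in $R_t$.
\item Add the selected candidates of $R_t$.
\item While more than $2B$ candidates are stored, double $W$.
\end{enumerate}
At the end, output $W/B$ times the number of stored candidates. At most $3B$ are ever stored, and Step 4 doubles $W$ at most $\ell+1$ times. This gives the resource bounds.

When a candidate of $R_i$ is tested against $R_t$, we have $v_t\le W\le v_i/\gamma$. Hence $|R_t|\le2|R_i|/\gamma$. Take a union bound over all candidates and all later ranges satisfying this inequality. Except with probability $O(BM^2\gamma)\le\delta/3$, every such test is correct.

For a fixed $W\ge\max_{i\le t}v_i$, let $X_t(W)$ count the candidates of $R_1,\ldots,R_t$ that are selected at scale $W$ and whose points lie in no later range up to $R_t$. If the tests are correct, this is the number stored after Step 3 when the scale is $W$. It is a sum of independent indicators. By Property 1,
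\[
\E X_t(W)=\frac BW\sum_{i\le t}\Bigl|R_i\setminus\bigcup_{i<j\le t}R_j\Bigr|\pm O(BM\gamma)=\frac{B|U_t|}{W}\pm\eps .
\]

Let $W^*$ be the least power of two with $W^*\ge F$. By the Chernoff bound, $X_t(W^*)\le2B$ for all $t$, except with probability $Me^{-B/4}\le\delta/3$. In that case the scale never exceeds $W^*$.

The final scale is then one of the at most $\log M+3$ powers of two between $\max_iv_i\ge F/(2M)$ and $W^*<2F$. Each of these has $BF/W>B/2$. So its estimate lies outside $(1\pm\eps)F$ with probability at most $2e^{-\Omega(\eps^2B)}$. A union bound over these scales adds at most $\delta/3$.
\end{proof}

Even singletons require $\Omega(\eps^{-2})$ bits once $M$ and $2^{nd}$ are at least $C\eps^{-2}$~\cite{Woo}. The space in Theorem~\ref{thm:high} is therefore optimal up to the factor $L^{O(1)}$.

\section{From Streaming Back to Counting}\label{sec:count}

Let $\varphi$ have $k$ terms, and let $|\varphi|$ be $k$ plus the number of occurrences of literals. We assume that every variable occurs. Theorem~\ref{thm:dnf} already counts the solutions in time $\tO(kn^2+k/\eps+1/\eps^2)$ for constant $\delta$. With the whole formula available, we can replace $kn^2$ by $|\varphi|$.

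Terms that differ in many literals hardly overlap; Bringmann et al.~\cite{BLNRW} use a similar fact about the shapes of boxes. We therefore cluster similar terms and adapt the hash function to each cluster, so that each term gives a very small linear system. The clustering combines bit sampling~\cite{IM}, the spanner construction of~\cite{HIS}, and the random shifts of~\cite{MPX}.

\subsection{Clustering the Terms}

Put $L=\lceil\log(100k/\eps)\rceil$, and identify a term with its set of solutions. Delete contradictory terms, and output zero if none remain. Let $w_0$ be the least width and put $v=2^{n-w_0}$. Deleting the terms wider than $w_0+L$ loses at most $kv2^{-L}\le\eps v/100$ solutions. From now on $F$ counts the solutions of the remaining formula, so $v\le F\le kv$.

The \emph{distance} between two terms is the size of the symmetric difference of their sets of literals.

\begin{lemma}\label{lem:cluster}
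In time $\tO(|\varphi|)$, with probability at least $0.99$, one can find $J=O(L)$ partitions of the terms into clusters with the following properties. Any two terms in a cluster are at distance $O(L^3)$. Each cluster $\mathcal C$ has sets $Q_{\mathcal C}\subseteq P_{\mathcal C}$, each given as a union of some of its terms, and summing over all clusters of all partitions,
\[
\sum_{\mathcal C}|P_{\mathcal C}\setminus Q_{\mathcal C}|\in(1\pm\eps/100)F,
\qquad
\sum_{\mathcal C}|P_{\mathcal C}|\le2JF .
\]
\end{lemma}

\begin{proof}
Call two terms \emph{near} if their distance is at most $6L$. Two terms that are not near have at least $w_0+3L$ distinct literals between them, so they share at most $v2^{-3L}$ solutions. Call a solution \emph{regular} if the terms containing it are pairwise near. At most $k^2v2^{-3L}\le\eps F/(100k)$ solutions are irregular.

\emph{A sparse graph.} Repeat the following $O(L)$ times. Choose each of the $2n$ literals with probability $1/(6L)$, group the terms by the set of chosen literals they contain, and join each term to the first term of its group. A near pair shares a group with probability at least $1/4$. A pair at distance above $60L^2$ does so with probability at most $e^{-10L}$. So with probability at least $0.999$, every near pair is joined by a path of at most two edges, and every edge joins terms at distance at most $60L^2$.

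\emph{The partitions.} Each term $T$ draws an independent integer $\eta_T\ge0$ with $\Pr[\eta_T\ge i]=(15/16)^i$. A term $T'$ joins the cluster of the $T$ that maximizes $\eta_T$ minus the graph distance from $T$ to $T'$, with ties broken by index. One shortest-path computation finds this partition.

Call a term \emph{$r$-padded} if its cluster contains its ball of radius $r$ in the graph. Condition on $T$ winning at $T'$ and on all the other draws. This says only that $\eta_T$ is at least some threshold. It exceeds that threshold by at least $9$ with probability $(15/16)^9>1/2$, and then $T'$ is $4$-padded.

Take $J=O(L)$ independent partitions. With probability at least $0.999$, all draws are $O(L)$ and every term is $4$-padded in some partition. Clusters then have graph diameter $O(L)$, which gives the distance bound.

\emph{The sets.} The \emph{color} of a term is the index of the first partition in which it is $4$-padded. For a cluster $\mathcal C$ of partition $j$, let $P_{\mathcal C}$ be the union of its $2$-padded terms of color at most $j$. Let $Q_{\mathcal C}$ be the union of those of color less than $j$.

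Let $x$ be regular. If a term containing $x$ is $4$-padded in $\mathcal C$, then every term containing $x$ is $2$-padded in $\mathcal C$. Now $x\in P_{\mathcal C}\setminus Q_{\mathcal C}$ requires that $\mathcal C$ have a term of color exactly $j$ containing $x$, and such a term is $4$-padded. So $x\in P_{\mathcal C}\setminus Q_{\mathcal C}$ exactly when $j$ is the least color among the terms containing $x$ and $\mathcal C$ holds all these terms. This happens for exactly one cluster. By $2$-padding, $x$ also lies in at most one $P_{\mathcal C}$ in each partition.

An irregular solution lies in at most $k$ sets $P_{\mathcal C}$ in each partition. At most $k$ of the sets $P_{\mathcal C}\setminus Q_{\mathcal C}$ are nonempty, because each term has one color. Both bounds follow.
\end{proof}

\subsection{Counting within the Clusters}

\begin{theorem}\label{thm:count}
An $(\eps,\delta)$-estimate of the number of solutions of a DNF formula $\varphi$ with $k$ terms can be computed in time
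\[
\tO\bigl((|\varphi|+k/\eps+1/\eps^2)\log(1/\delta)\bigr).
\]
\end{theorem}

\begin{proof}
First approximate $F$ within a factor of $2$, with probability $0.99$, in expected time $O(|\varphi|\log 2k)$~\cite{KLM,BHS}. Put $K=C/\eps^2$, and choose an integral power of two $\rho$ with $K\le\rho F\le8K$. Apply Lemma~\ref{lem:cluster}, and treat the clusters independently.

\emph{The sample.} Fix a cluster and a term $T_0$ in it. Let $S$ be the set of variables absent from $T_0$. Write an assignment as $(u,z)$, where $u\in\{0,1\}^S$ and $z$ records which literals of $T_0$ it violates. Since $v2^{-L}\le2^{|S|}\le v$, we can write $\rho\,2^{|S|}=2^{a-e}$ with nonnegative integers $a,e=O(L)$.

Let $y$ range over $\{0,1\}^a$. Choose independent, uniformly random affine maps of $(y,z)$:
\[
u(y,z)\in\{0,1\}^S,\qquad h(y,z)\in\{0,1\}^e,\qquad g(y,z)\in\{0,1\}^b,
\]
where $b=O(L)$ is sufficiently large. For a set $X$ of assignments, define
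\[
\widetilde X=\{(y,z): h(y,z)=0\text{ and }(u(y,z),z)\in X\}.
\]
This operation preserves unions and differences. By pairwise independence, $|\widetilde X|$ has mean $2^{a-e-|S|}|X|=\rho|X|$ and variance at most its mean.

Chebyshev's inequality and Lemma~\ref{lem:cluster} now show that, with probability $0.99$,
\[
\rho^{-1}\sum_{\mathcal C}\bigl(|\widetilde P_{\mathcal C}|-|\widetilde Q_{\mathcal C}|\bigr)\in(1\pm\eps/2)F .
\]
By Markov's inequality, $\sum_{\mathcal C}|\widetilde P_{\mathcal C}|=O(JK)$ with probability $0.99$. Given this, with probability $0.99$ each cluster's map $g$ is injective on $\widetilde P_{\mathcal C}$. It therefore suffices to find the sizes of $g(\widetilde P_{\mathcal C})$ and $g(\widetilde Q_{\mathcal C})$.

\emph{The computation.} A term $T$ of the cluster is at distance at most $D=O(L^3)$ from $T_0$. Their common literals force all but at most $D$ bits of $z$ to be zero. Each of the at most $D$ other literals of $T$ gives one affine equation. Thus $\widetilde T$ is described by at most $e+D$ equations in at most $a+D$ unknowns.

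Gaussian elimination describes $g(\widetilde T)$ in time $L^{O(1)}$. It reads only $L^{O(1)}$ entries of the random maps, which we draw on first use and keep in a dictionary. Comparing $T$ with $T_0$ takes time nearly linear in the width of $T$, since their widths differ by at most $L$. Over all $J$ partitions this costs $\tO(|\varphi|)$.

Finally, run \ListUnion\ on these affine spaces with caps $1,2,4,\ldots$ until it lists $g(\widetilde P_{\mathcal C})$. Do the same for $g(\widetilde Q_{\mathcal C})$. Since $\sum_{\mathcal C}|\mathcal C|\le Jk$, the expected time is
\[
\sum_{\mathcal C}\tO\Bigl(|\mathcal C|\sqrt{1+|\widetilde P_{\mathcal C}|}+|\widetilde P_{\mathcal C}|\Bigr)=\tO(k\sqrt K+K).
\]
Stop the whole algorithm if it exceeds a large constant times its time bound. It then returns an estimate within $1\pm\eps$ of the original count with probability at least $3/4$. Take the median of $O(\log(1/\delta))$ runs.
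\end{proof}

\section{Conclusion and Future Outlook}\label{sec:end}

Streams of DNF sets and affine spaces can be processed in polynomial time with the same memory, up to a constant factor, as streams of single elements. The same holds for ranges of logarithmic dimension. Three questions remain.

\begin{description}
\item[Ranges without restrictions.] Can space $O(nd+\eps^{-2}\log(1/\delta))$ be combined with polynomial time for every dimension and stream length? When $d$ is large and $M$ is exponential in $nd$, Theorem~\ref{thm:range} is slow and Theorem~\ref{thm:high} does not improve on~\cite{Nandi}. The question in~\cite{PVBM} of a purely hashing-based algorithm with time polynomial in $d$ is also left open.

\item[The term $k/\eps$.] Can \#DNF be approximated in time $\tO(|\varphi|+1/\eps^2)$? Our bottleneck is the subspaces of half dimension in Proposition~\ref{prop:list}.

\item[Weights.] Theorem~\ref{thm:count} uses the affine structure of a term under the uniform distribution. We do not know the same bound for weighted \#DNF.
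\end{description}

\end{document}
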